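\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic geometries without lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuum of pairwise non-quasi-isometric, unimodular, totally disconnected hyperbolic groups, none of which is quasi-isometric to a locally compact group that contains a lattice. In particular, there are hyperbolic vertex-transitive graphs that are not quasi-isometric to any Cayley graph. The same construction yields infinitely many compact special cube complexes with a common universal cover and pairwise incommensurable hyperbolic fundamental groups. This disproves Haglund's conjectural extension of Leighton's theorem. Lattices are excluded by the method that Bader, Furman and Sauer developed for lattice envelopes.
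\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
A compactly generated locally compact group $G$ carries a word metric, well defined up to quasi-isometry, and $G$ is called \textbf{hyperbolic} if this metric is Gromov hyperbolic. We write \textbf{tdlc} for totally disconnected and locally compact. By a \textbf{lattice} in $G$ we mean a discrete subgroup of finite invariant covolume, and we call it \textbf{uniform} if it is cocompact. Only unimodular groups can contain lattices. A uniform lattice is finitely generated and quasi-isometric to $G$.

There are two classical families of non-discrete hyperbolic groups: simple Lie groups of rank one, and closed cocompact groups of automorphisms of locally finite trees. Every unimodular group in these families contains a uniform lattice, by theorems of Borel~\cite{Borel} and Bass--Kulkarni~\cite{BK}.

The general theory is due to Caprace--Cornulier--Monod--Tessera~\cite{CCMT}. Non-elementary amenable hyperbolic groups are never unimodular. Many of them are not quasi-isometric to discrete groups, but the totally disconnected ones are quasi-isometric to trees. A non-amenable hyperbolic group is, modulo a compact normal subgroup, either a Lie group of rank one or a tdlc group; see also~\cite{Margolis}. The totally disconnected case leads to the following problem. We refer to~\cite{CCMT,Cornulier} for its context, and to~\cite{CKM} for a theorem in which the existence of a uniform lattice enters as a hypothesis.

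\begin{prob}\label{P:existence}
Does every unimodular hyperbolic group contain a lattice? Is every hyperbolic tdlc group quasi-isometric to a finitely generated group?
\end{prob}

The second question is the hyperbolic case of Woess's question~\cite{Woess} whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a Cayley graph. Eskin--Fisher--Whyte~\cite{EFW} answered Woess's question negatively, using Diestel--Leader graphs that are neither hyperbolic nor unimodular. Compactly generated unimodular tdlc groups without lattices are also known. An example is Neretin's group~\cite{BCGM}, which is not hyperbolic.

Where uniform lattices exist, one asks whether they are unique up to commensurability. For trees this is Leighton's theorem~\cite{Leighton}: finite graphs with a common universal cover have a common finite cover. The analogue for products of trees is false~\cite{BM,Wise-CSC}, but the counterexamples involve complexes that are not virtually special in the sense of Haglund--Wise~\cite{HW}. Haglund~\cite{Haglund06} proposed that Leighton's theorem extends to special cube complexes; see~\cite{Woodhouse} for a discussion of this conjecture.

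\begin{prob}\label{P:uniqueness}
Do two compact special cube complexes with isomorphic universal covers have a common finite cover?
\end{prob}

The answer is positive for several families of complexes, by work of Haglund~\cite{Haglund06}, Huang~\cite{Huang}, Woodhouse~\cite{Woodhouse} and Shepherd~\cite{Shepherd}. Commensurability theorems for hyperbolic graphs of groups were proved by Shepherd--Woodhouse~\cite{ShW} and Margolis--Shepherd--Stark--Woodhouse~\cite{MSSW}. The latter authors ask whether symmetric spaces are the only source of hyperbolic groups that act geometrically on a common space without being virtually isomorphic.

\subsection{Main result}
Our main result answers both parts of Problem~\ref{P:existence} in the negative. We write $E^0$ for the identity component of a locally compact group $E$. A subgroup $\Delta<\Gamma$ is \textbf{commensurated} if it is commensurable with each of its conjugates. In that case a finite generating set $S$ of $\Gamma$ defines a locally finite \textbf{coset graph} on $\Gamma/\Delta$, with edges $\{\gamma\Delta,\gamma s\Delta\}$ for $\gamma\in\Gamma$ and $s\in S$.

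\begin{mthm}[Hyperbolic geometries without lattices]\label{T:main}\hfill{}\\
There is a family of $2^{\aleph_0}$ pairwise non-quasi-isometric, locally finite, hyperbolic $\mathrm{CAT}(0)$ cube complexes such that each member $X$ has the following properties.
\begin{enumerate}
\item Some unimodular, non-amenable tdlc group acts on $X$ continuously, properly and cocompactly.
\item Let $E$ be a locally compact group such that $E$ or $E/E^0$ is compactly generated and quasi-isometric to $X$. Then $E$ contains no lattice, uniform or not.
\item If $\Delta$ is a finitely generated commensurated subgroup of a finitely generated group $\Gamma$, then the coset graph $\Gamma/\Delta$ is not quasi-isometric to $X$.
\end{enumerate}
\end{mthm}

By (2), the group in (1) does not acquire a lattice even after taking its product with a connected Lie group.

The proof of (2) and (3) follows the method of Bader--Furman--Sauer~\cite{BFS}, who study the opposite problem of finding all locally compact groups that contain a given group as a lattice. They intersect the lattice with an open subgroup which, by the solution of Hilbert's fifth problem, is a compact extension of a Lie group. The intersection is a commensurated subgroup to which the classical theory of lattices applies. The totally disconnected part is then controlled by quasi-isometric rigidity. We use both steps.

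In~\cite{BFS} compact normal subgroups are divided out, and they are indeed invisible in the large-scale geometry of a group. The new point here is that a compact normal subgroup of an \emph{open subgroup} can be visible. Every group quasi-isometric to $X$ has an open subgroup that is a compact extension of a lattice in $\Isom(\bbH^4)$. The boundary of $X$ records a cohomology class that prevents this extension from virtually splitting.

The supply of such classes comes from an idea of de~la~Salle--Tessera~\cite{dlST}. They use finitely generated subgroups with infinite $H^2(\,\cdot\,;\bbF_2)$ to produce a continuum of large-scale simply connected vertex-transitive graphs. Their graphs are all quasi-isometric to one Cayley graph.

\subsection{Applications}
The proofs of the next two theorems are given in~\S\ref{S:applications}. A graph is called \textbf{unimodular vertex-transitive} if it has a vertex-transitive, closed, unimodular group of automorphisms.

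\begin{mthm}[Woess's question for hyperbolic graphs]\label{T:Woess}\hfill{}\\
There are $2^{\aleph_0}$ quasi-isometry classes of connected, locally finite, hyperbolic, unimodular vertex-transitive graphs that contain no Cayley graph of a finitely generated group.
\end{mthm}

Using first instead of second cohomology in the same construction, we answer Problem~\ref{P:uniqueness} and the question from~\cite{MSSW}.

\begin{mthm}[Failure of Leighton's theorem for special cube complexes]\label{T:Haglund}\hfill{}\\
There are compact special cube complexes $M_1,M_2,\dots$ with isomorphic universal covers whose fundamental groups are hyperbolic and pairwise not abstractly commensurable. In particular, no two of these complexes have a common finite cover. The boundary of these groups is not a sphere, so they are not uniform lattices in Lie groups of rank one.
\end{mthm}

The boundaries of our examples have local cut points. Thus Theorem~\ref{T:Haglund} does not address the question, also raised in~\cite{MSSW}, whether hyperbolic groups with Menger curve boundary are quasi-isometrically rigid.

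\subsection{Structure of the paper}
In~\S\ref{S:gluing} we glue copies of a hyperbolic cube complex along a pattern of lines and describe the boundary of the result. In~\S\ref{S:signs} we attach a graph $W$ to a hyperbolic group and a finitely generated subgroup, and we count the symmetric double covers of $W$.

In~\S\ref{S:complexes} we apply the gluing construction twice. The first gluing produces the vertices of a double cover of $W$, and the second produces its edges. We then recover the double cover from the topology of the boundary. Theorem~\ref{T:main} is proved in~\S\ref{S:proof}.

\section{Gluing along line patterns}\label{S:gluing}

\subsection{Line patterns}
By a \emph{geometry} we mean a locally finite, hyperbolic $\mathrm{CAT}(0)$ cube complex whose automorphism group acts cocompactly. Its $\mathrm{CAT}(0)$ metric is quasi-isometric to the metric of its $1$-skeleton, and its visual boundary is its Gromov boundary. We use~\cite{BH} for basic facts on $\mathrm{CAT}(0)$ and hyperbolic spaces, together with the following two results.

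\begin{theorem}\label{T:cubes}
Let $Z$ be a uniformly locally finite $\mathrm{CAT}(0)$ cube complex.
\begin{enumerate}
\item \textup{(\cite{Chepoi}, \cite{Hagen})} $Z$ is hyperbolic if and only if, for some $m$, the square grid $\{0,\dots,m\}^2$ does not embed isometrically in the $1$-skeleton of $Z$.
\item \textup{(\cite{Haglund08}, \cite{SW})} If $Z$ is hyperbolic, then the smallest convex subcomplex containing a quasiconvex set of vertices lies in a bounded neighbourhood of that set.
\end{enumerate}
\end{theorem}

Let $Z$ be a geometry and let $\ell\subset\partial Z$ be a \emph{pair}, that is, a set of two points. Let $C_\ell$ be the smallest convex subcomplex containing all combinatorial geodesics that join the two points. By Theorem~\ref{T:cubes}(2), $C_\ell$ is at finite Hausdorff distance from any such geodesic, so $\partial C_\ell=\ell$.

\begin{definition}
A \emph{line pattern} in a geometry $Z$ is a non-empty set $\calL$ of pairwise disjoint pairs in $\partial Z$ such that the family $(C_\ell)_{\ell\in\calL}$ is locally finite and the group $\Aut(Z,\calL)$ of automorphisms preserving $\calL$ acts cocompactly on $Z$.
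\end{definition}

\begin{lemma}\label{L:pattern}
Let a locally compact group $G$ act continuously, properly and cocompactly on a geometry $Z$. Let $g_1,\dots,g_r\in G$ be loxodromic elements with open centralizers, and let $\calL$ consist of the $G$-translates of their pairs of fixed points. If distinct members of $\calL$ are disjoint, then $\calL$ is a line pattern.
\end{lemma}

\begin{proof}
Let $\ell$ be the fixed pair of $g_i$, and choose a compact set $B_0$ with $\gen{g_i}B_0=C_\ell$. Let $B\subset Z$ be compact. Every translate of $C_\ell$ that meets $B$ has the form $gC_\ell$ with $g$ in the compact set $\{g\mid gB_0\cap B\neq\emptyset\}$. The stabilizer of $\ell$ contains the centralizer of $g_i$, so it is open, and finitely many of its left cosets cover this compact set.
\end{proof}

\subsection{The gluing construction}
Let $\calL$ be a line pattern in $Z$ and let $q\geq2$. Let $F(\calL,q)$ be the free product of cyclic groups $\gen{t_\ell}$ of order $q$, one for each $\ell\in\calL$. Let $T(\calL,q)$ be its Bass--Serre tree. The vertices of this tree are the elements $w\in F(\calL,q)$ and the cosets $w\gen{t_\ell}$, and each coset is joined to its $q$ elements.

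We build a cube complex $Z[\calL,q]$ over this tree. To a vertex $w$ we assign the \emph{copy} $\{w\}\times Z$, and to a vertex $w\gen{t_\ell}$ the \emph{spine} $\{w\gen{t_\ell}\}\times C_\ell$. Copies and spines are called \emph{vertex spaces}. For the edge $b$ from $w$ to $w\gen{t_\ell}$ we attach $C_\ell\times[0,1]$, at one end to $\{w\}\times C_\ell$ and at the other end to the spine. Let $\frh_b$ be the hyperplane $C_\ell\times\{1/2\}$. The hyperplanes $\frh_b$ are pairwise disjoint.

All gluings are along convex subcomplexes. Hence $Z[\calL,q]$ is a $\mathrm{CAT}(0)$ cube complex in which the vertex spaces are convex~\cite[Chapter~II.11]{BH}. It is locally finite because $(C_\ell)$ is a locally finite family.

The group $F(\calL,q)$ acts on $Z[\calL,q]$, simply transitively on the copies. An element $g\in\Aut(Z,\calL)$ and a function $u\in\{\pm1\}^\calL$ act on $F(\calL,q)$ by $t_\ell\mapsto t_{g\ell}$ and $t_\ell\mapsto t_\ell^{u(\ell)}$, respectively. They act on $Z[\calL,q]$ by extending
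\[
g(w,z)=(g(w),gz),\qquad u(w,z)=(u(w),z).
\]
Altogether we obtain a cocompact action of
\[
F(\calL,q)\rtimes\bigl(\{\pm1\}^\calL\rtimes\Aut(Z,\calL)\bigr).
\]
We identify $Z$ with the copy $\{1\}\times Z$. An isomorphism of pairs $(Z,\calL)\cong(Z',\calL')$ extends to an isomorphism $Z[\calL,q]\cong Z'[\calL',q]$.

\begin{lemma}\label{L:hyperbolic}
The complex $Z[\calL,q]$ is a geometry.
\end{lemma}

\begin{proof}
Only hyperbolicity remains to be shown. Choose $m_0$ such that the grid of side $m_0$ does not embed isometrically in $Z$. For $\ell\neq\ell'$, the set of points of $C_\ell$ within distance $m_0$ of $C_{\ell'}$ is bounded, since the two pairs are disjoint. By cocompactness and local finiteness, only finitely many $\Aut(Z,\calL)$-orbits of couples $(\ell,\ell')$ give a non-empty set. So all these sets have diameter at most some $m_1$.

Suppose that a grid of side $m\geq4m_0$ embeds isometrically in $Z[\calL,q]$. Since the hyperplanes $\frh_b$ are disjoint, those that meet the grid all cross it in the same direction. They cut the grid into strips of length $m$, which lie alternately in copies and in spines. Each strip has width less than $m_0$, so there are at least four strips.

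Therefore some strip lies in a copy and has a hyperplane $\frh_b$ on each side. These two hyperplanes are distinct, because the grid is isometrically embedded. The long sides of the strip thus lie in $C_\ell$ and $C_{\ell'}$ with $\ell\neq\ell'$, and so $m\leq m_1$. Now apply Theorem~\ref{T:cubes}(1).
\end{proof}

\subsection{The boundary}
Call a topological space \emph{inseparable} if it is infinite and remains connected after the removal of any set of at most two points. Recognizing vertex spaces by this property is a standard device; compare~\cite{Bowditch,KK}.

\begin{lemma}\label{L:boundary}
Let $Z'=Z[\calL,q]$ and $T=T(\calL,q)$.
\begin{enumerate}
\item The boundaries of two distinct vertex spaces meet only if these are a spine and an adjacent copy, or two copies adjacent to one spine. The intersection is then the boundary of that spine.
\item There is an injection $\partial T\to\partial Z'$ whose image is the complement of the union of the boundaries of the copies. Along a ray in $T$, the boundaries of the vertex spaces converge to the image of the end of the ray.
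\item Every inseparable subset of $\partial Z'$ lies in the boundary of a copy.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\frh_b$ divides $Z'$ into two closed convex half-spaces. We call their boundaries the two \emph{sides} of $b$. The sides are closed, they cover $\partial Z'$, and they intersect exactly in the pair $\partial\frh_b$. To see this, represent boundary points by rays that start in $\frh_b$.

(1) A common point of the two boundaries lies in $\partial\frh_b$ for every edge $b$ of the path joining the corresponding vertices of $T$. If this path has a copy in its interior, then the two edges at that copy have disjoint pairs. The remaining cases are those listed.

(2) A ray in $T$ determines a nested sequence of half-spaces whose distance from a base point tends to infinity. A geodesic line joining two boundary points of a convex set stays uniformly close to that set. So the corresponding nested compact sides have exactly one common point, and we map the end of the ray to it. This also gives the statement about convergence.

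Suppose that this point also belongs to another end of $T$ or to the boundary of a copy. Then it lies on both sides of every edge along some ray of $T$, which is impossible as in (1). Finally, a geodesic ray in $Z'$ crosses each $\frh_b$ at most once. So it either follows a ray of $T$ or stays in a bounded neighbourhood of a copy.

(3) Let $\Sigma$ be inseparable. For each edge $b$, the set $\Sigma\setminus\partial\frh_b$ is non-empty and connected. Hence $\Sigma$ lies on exactly one side of $b$, and we orient $b$ towards that side. Since $\Sigma$ is infinite, no vertex has two outgoing edges. By the proof of (2) there is no oriented ray. So there is a vertex with no outgoing edge. The half-spaces containing its vertex space intersect in a bounded neighbourhood of that vertex space, whose boundary therefore contains $\Sigma$. It is a copy, because the boundary of a spine is finite.
\end{proof}

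\section{Symmetric double covers}\label{S:signs}

\subsection{Signings}
The following data are fixed in this section and the next.

\begin{setup}\label{setup}
Let $\Lambda$ be a torsion-free hyperbolic group with inseparable boundary, acting freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex $A$. Let $\gen{a}$ be a maximal cyclic subgroup of $\Lambda$, and let $H<\Lambda$ be a finitely generated non-cyclic subgroup that contains $a$.
\end{setup}

The subgroup $\gen{a}$ is malnormal, and distinct translates of the fixed pair of $a$ in $\partial A$ are disjoint. We identify the set of these translates with $Y=\Lambda/\gen{a}$. By Lemma~\ref{L:pattern}, $Y$ is a line pattern in $A$.

Choose $h_1,\dots,h_r\in H\setminus\gen{a}$ that generate $H$ together with $a$, and put $e_i=\{\gen{a},h_i\gen{a}\}$. If $e_i$ and $e_j$ lie in the same $\Lambda$-orbit, then $h_j\in\gen{a}h_i^{\pm1}\gen{a}$. After discarding redundant generators we may therefore assume that the orbits are distinct. Let $W$ be the simple graph with vertex set $Y$ and edges $\lambda e_i$, where $\lambda\in\Lambda$ and $1\le i\le r$.

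The group $\Lambda$ acts freely on the edges of $W$, since the square of an element preserving an edge fixes two vertices. The component $W^0$ of the vertex $\gen{a}$ has vertex set $H/\gen{a}$ and stabilizer $H$. The other components are its translates.

A \emph{signing} is a function $\sigma$ from the edges of $W$ to $\{\pm1\}$. It defines a double cover $W_\sigma\to W$ with vertex set $Y\times\{\pm1\}$, in which $(y,\varepsilon)$ is joined to $(y',\sigma(e)\varepsilon)$ for each edge $e=\{y,y'\}$. The group
\[
D=\{\pm1\}^Y\rtimes\Lambda
\]
acts on $Y\times\{\pm1\}$ by $u(y,\varepsilon)=(y,u(y)\varepsilon)$ and $\lambda(y,\varepsilon)=(\lambda y,\varepsilon)$. It consists of all permutations that cover an element of $\Lambda$. It also acts on signings, by
\[
(u\sigma)(\{y,y'\})=u(y)u(y')\sigma(\{y,y'\}),\qquad(\lambda\sigma)(e)=\sigma(\lambda^{-1}e),
\]
and each $d\in D$ maps $W_\sigma$ isomorphically onto $W_{d\sigma}$.

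The orbits of $\{\pm1\}^Y$ on signings are called \emph{switching classes}. They correspond to the isomorphism classes of double covers of $W$. Let $D_\sigma<D$ be the stabilizer of $\sigma$. The kernel of $D_\sigma\to\Lambda$ is the compact group $K$ of functions $Y\to\{\pm1\}$ that are constant on the components of $W$. We give $D_\sigma$ the topology in which $K$ is an open subgroup.

\begin{definition}
A signing $\sigma$ is \emph{homogeneous} if $D_\sigma\to\Lambda$ is surjective, that is, if its switching class is $\Lambda$-invariant. It is \emph{periodic} if there is a subgroup $\Theta<D_\sigma$ such that $\Theta\cap K$ is finite and the image of $\Theta$ has finite index in $\Lambda$.
\end{definition}

Both properties depend only on the switching class.

\subsection{Counting switching classes}

\begin{lemma}\label{L:few}
There are only countably many periodic switching classes.
\end{lemma}

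\begin{proof}
A group $\Theta$ as in the definition is finitely presented. So there are only countably many possibilities for $\Theta$ together with its homomorphism to $\Lambda$. Fix one of them. Then $\Theta$ acts on $W$ with finitely many orbits of vertices and of edges, and with virtually cyclic vertex stabilizers.

A $\Theta$-set with an equivariant two-to-one map onto $Y$ is determined, up to isomorphism over $Y$, by a homomorphism to $\{\pm1\}$ on one vertex stabilizer from each orbit. There are finitely many choices. Given such a set, a $\Theta$-invariant double cover of $W$ with this vertex set is determined by one of the two possible matchings over one edge from each orbit. Again there are finitely many choices.
\end{proof}

\begin{lemma}\label{L:many}
If $H_2(H;\bbF_2)$ is infinite-dimensional, then there are $2^{\aleph_0}$ homogeneous switching classes.
\end{lemma}

\begin{proof}
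The group $H^2(H;\bbF_2)$ is the dual of $H_2(H;\bbF_2)$. So there are $2^{\aleph_0}$ inequivalent central extensions $\tilde H$ of $H$ by $\bbZ/2$.

Given $\tilde H$, choose lifts $\tilde a$ and $\tilde h_i$. Form the graph on $\tilde H/\gen{\tilde a}$ whose edges are the $\tilde H$-translates of the edges $\{\gen{\tilde a},\tilde h_i\gen{\tilde a}\}$. Since $a$ has infinite order and $H$ acts freely on the edges of $W^0$, this graph is a double cover of $W^0$.

As $W^0$ is connected, the group of all automorphisms of this cover that lift elements of $H$ is an extension of $H$ by a group of order two. It is therefore equal to $\tilde H$. So the cover determines the extension, and we obtain $2^{\aleph_0}$ distinct $H$-invariant switching classes on $W^0$. Transporting such a class to the other components by representatives of $\Lambda/H$ gives a $\Lambda$-invariant switching class on $W$.
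\end{proof}

\section{The complexes $X_\sigma$}\label{S:complexes}

\subsection{Construction}
We first glue three copies of $A$ along each line of $Y$. Put
\[
V=A[Y,3],\qquad F=F(Y,3),\qquad T=T(Y,3).
\]
The group $F\rtimes D$ acts on $V$. We identify $(y,\varepsilon)\in Y\times\{\pm1\}$ with the vertex $t_y^\varepsilon$ of $T$. These are exactly the vertices at distance two from the vertex $1$, and the identification is $D$-equivariant. By Lemma~\ref{L:boundary}(2) we regard $\partial T$ as a subset of $\partial V$.

Let $\sigma$ be a signing. For an edge $e=\{y,y'\}$ of $W$ put
\[
g_e=t_y\,t_{y'}^{-\sigma(e)}\in F.
\]
This element translates an axis in $T$. It is therefore loxodromic on $V$, and its fixed pair consists of the two ends of the axis. Interchanging $y$ and $y'$ replaces $g_e$ by a conjugate of $g_e^{\pm1}$. Call the $F$-translates of these axes \emph{$\sigma$-lines}, and let $\calL_\sigma$ be the set of their pairs of ends.

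\begin{lemma}\label{L:lines}
Let $\sigma$ be a signing.
\begin{enumerate}
\item Two vertices at distance two from $1$ lie on a common $\sigma$-line through $1$ if and only if they are adjacent in $W_\sigma$. That line is then unique.
\item We have $d\calL_\sigma=\calL_{d\sigma}$ for every $d\in D$.
\item If $\sigma$ is homogeneous, then $\calL_\sigma$ is a line pattern in $V$, invariant under $F\rtimes D_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements of $F$ on the axis of $g_e$ are, in order,
\[
\dots,\ t_{y'}^{\sigma(e)},\ 1,\ t_y,\ g_e,\ \dots
\]
They form two $\gen{g_e}$-orbits. So the $F$-translates of the axis that pass through $1$ are the axis itself and its translate by $t_y^{-1}$. The first joins $(y,1)$ to $(y',\sigma(e))$, and the second joins $(y,-1)$ to $(y',-\sigma(e))$. These are the two edges of $W_\sigma$ over $e$.

(2) This is clear for $d\in\Lambda$. A function $u$ maps $g_e$ to $t_y^{u(y)}t_{y'}^{-u(y')\sigma(e)}$. This element equals $t_yt_{y'}^{-(u\sigma)(e)}$ if $u(y)=1$, and it is conjugate to the inverse of that element if $u(y)=-1$.

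(3) The group $F\rtimes D_\sigma$, with $F$ discrete, acts continuously and cocompactly on $V$. The action is proper, since the stabilizer of a vertex of $A$ is $K$. By (2) the group preserves $\calL_\sigma$, and by homogeneity it has at most $r$ orbits on $\calL_\sigma$. Two $\sigma$-lines with a common end share a ray, so they coincide by (1). Finally, $g_e$ commutes with the open subgroup $\{u\in K\mid u(y)=1\}$. Hence Lemma~\ref{L:pattern} applies.
\end{proof}

\begin{remark}
In (3), every element of the discrete normal subgroup $F$ commutes with an open subgroup of $K$, although no non-trivial element of $K$ commutes with all of $F$. The same phenomenon for a normal and a commensurated subgroup is what the condition (NbC) of~\cite{BFS} excludes. Here it allows a locally finite pattern to be invariant under a non-discrete group. By (1), $W_\sigma$ is an infinite version of the Whitehead graph of a line pattern~\cite{CM}.
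\end{remark}

For a homogeneous signing $\sigma$ we define
\[
X_\sigma=V[\calL_\sigma,2],\qquad F_\sigma=F(\calL_\sigma,2),\qquad G_\sigma=F_\sigma\rtimes(F\rtimes D_\sigma),
\]
where $F_\sigma$ is given the discrete topology.

\begin{prop}\label{P:group}
The complex $X_\sigma$ is a geometry, and its isomorphism type depends only on the switching class of $\sigma$. The group $G_\sigma$ is a unimodular, non-amenable tdlc group that acts continuously, properly and cocompactly on $X_\sigma$.
\end{prop}

\begin{proof}
The first assertion follows from Lemmas~\ref{L:hyperbolic} and~\ref{L:lines}. Each member of $\calL_\sigma$ has an open stabilizer in $F\rtimes D_\sigma$. So $G_\sigma$ is a topological group with the profinite open subgroup $K$, and its cocompact action on $X_\sigma$ is continuous. The action is proper because the stabilizer of a vertex of $A$ is $K$.

The group $D_\sigma$ has a compact open normal subgroup, so it is unimodular. A semidirect product of a discrete normal subgroup and a unimodular group is unimodular, so $G_\sigma$ is unimodular. It is not amenable because it contains the discrete subgroup $F$.
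\end{proof}

\subsection{Recovering the double cover from the boundary}
The complex $X_\sigma$ contains copies of $V$, which we call \emph{sheets}, and each sheet contains copies of $A$. The boundaries of the copies of $A$ are called \emph{pieces}. There are countably many pieces, and the group $F_\sigma\rtimes F$ permutes them simply transitively. We write $P=\partial A$ for the base piece. The vertex $(y,\varepsilon)$ of $W_\sigma$ corresponds to the piece $t_y^\varepsilon P$, which meets $P$ in the pair $y$.

\begin{prop}\label{P:rigid}
Let $\sigma$ and $\tau$ be homogeneous signings, and let $f\colon\partial X_\sigma\to\partial X_\tau$ be a homeomorphism. Then $f$ maps pieces onto pieces. If $f(P)=P$, then $f$ permutes the pairs $y\in Y$, and its action on the pieces $t_y^\varepsilon P$ is an isomorphism of graphs
\[
f_*\colon W_\sigma\to W_\tau
\]
that maps the fibre over $y$ to the fibre over $f(y)$.
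\end{prop}

\begin{proof}
By two applications of Lemma~\ref{L:boundary}(3), every inseparable subset of $\partial X_\sigma$ lies in a piece. Pieces are inseparable, and distinct pieces have at most two points in common. So the pieces are the maximal inseparable subsets, and they are preserved by $f$.

By Lemma~\ref{L:boundary}(1), the boundary of a sheet meets the boundaries of the other sheets exactly in the pairs of its pattern $\calL_\sigma$. These pairs consist of ends of $T$, which lie in no piece of the sheet. So pieces in different sheets are disjoint. On the other hand, any two pieces in one sheet are joined by a chain of intersecting pieces. By Lemma~\ref{L:boundary}(2), the boundary of a sheet is the closure of the union of its pieces. It follows that $f$ maps boundaries of sheets onto boundaries of sheets.

Now assume that $f(P)=P$. Then $f$ restricts to a homeomorphism of $\partial V$ that carries $\calL_\sigma$ onto $\calL_\tau$. By Lemma~\ref{L:boundary}(1), $T$ is the incidence graph of the pieces in $\partial V$ and their non-empty pairwise intersections. So $f$ induces an automorphism $\bar f$ of $T$ that fixes the vertex $1$ and permutes its neighbours $y\in Y$.

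By Lemma~\ref{L:boundary}(2), the restriction of $f$ to $\partial T$ is the boundary map of $\bar f$. Hence $\bar f$ carries the $\sigma$-lines onto the $\tau$-lines. The proposition now follows from Lemma~\ref{L:lines}(1).
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection*{Step 1. The choice of $\Lambda$ and $H$}
The reflection group of the right-angled $120$-cell is a uniform lattice in $\Isom(\bbH^4)$. It acts properly and cocompactly on its Davis complex $A$, which is a $\mathrm{CAT}(0)$ cube complex. It is virtually RFRS~\cite{Agol-RFRS}, and its first $\ell^2$-Betti number vanishes.

By Kielak's theorem~\cite{Kielak}, an infinite finitely generated group with these two properties has a finite index subgroup that maps onto $\bbZ$ with finitely generated kernel; see also~\cite{JNW}. We choose such a subgroup $\Lambda$ that is torsion-free, and we let $H$ be the kernel. The boundary $\partial\Lambda\cong S^3$ is inseparable.

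Let $M=\Lambda\backslash\bbH^4$, and let $r_i$ be the rank of $H_i(H;\bbF_2)$ as a module over $\bbF_2[\bbZ]$. The manifold $H\backslash\bbH^4$ is a connected, non-compact infinite cyclic cover of $M$. So $r_0=r_4=0$ and
\[
r_2-r_1-r_3=\chi(M)>0.
\]
Hence $H_2(H;\bbF_2)$ is infinite-dimensional.

Let $a$ generate the maximal cyclic subgroup containing some non-trivial element of $H$. Then $a\in H$ because $\Lambda/H$ is torsion-free. We are now in Setup~\ref{setup}. By Lemmas~\ref{L:few} and~\ref{L:many}, there are $2^{\aleph_0}$ switching classes that are homogeneous and not periodic.

\subsection*{Step 2. Distinguishing quasi-isometry classes}
We identify $P$ with $\partial\bbH^4$. Then $Y$ is the set of pairs of endpoints of the lifts of a closed geodesic of $M$. We use the pattern rigidity theorem of Schwartz.

\begin{theorem}[\cite{Schwartz}]\label{T:Schwartz}
Let $n\geq3$, and let $Y$ be the set of pairs of endpoints of the lifts to $\bbH^n$ of a closed geodesic in a closed hyperbolic $n$-manifold. If the boundary map of a quasi-isometry of $\bbH^n$ permutes $Y$, then it is the boundary map of an isometry.
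\end{theorem}

Let $\Lambda^+$ be the stabilizer of $Y$ in $\Isom(\bbH^4)$. The geodesics defined by $Y$ form a locally finite family whose endpoints are dense in $P$. So $\Lambda^+$ is discrete, and it contains $\Lambda$ with finite index.

Let $f$ be the boundary map of a quasi-isometry $X_\sigma\to X_\tau$, and suppose that $f(P)=P$. Since $A$ is convex, the quasi-isometry maps $A$ to within finite Hausdorff distance of $A$. So $f|_P$ is the boundary map of a quasi-isometry of $\bbH^4$. Proposition~\ref{P:rigid} and Theorem~\ref{T:Schwartz} give
\begin{equation}\label{E:moebius}
f|_P\in\Lambda^+.
\end{equation}

Any quasi-isometry $X_\sigma\to X_\tau$ can be made to satisfy $f(P)=P$ by composing it with an automorphism of $X_\tau$. Then $W_\tau$ is isomorphic, as a cover of $W$, to the translate of $W_\sigma$ by an element of the countable group $\Lambda^+$. Thus each quasi-isometry class contains $X_\sigma$ for only countably many switching classes.

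We may therefore choose $2^{\aleph_0}$ homogeneous, non-periodic signings whose complexes are pairwise non-quasi-isometric. These complexes form the required family. They satisfy (1) by Proposition~\ref{P:group}. For the rest of the proof $\sigma$ is one of the chosen signings and $X=X_\sigma$.

\subsection*{Step 3. An open subgroup that is a compact extension of a classical lattice}
Let $G$ be a compactly generated locally compact group that is quasi-isometric to $X$. Then $G$ acts continuously, properly and cocompactly by isometries on a proper geodesic space~\cite[\S2]{CCMT}, and this space is quasi-isometric to $X$. So $G$ acts continuously on $\partial X$ by boundary maps of quasi-isometries. The induced action on the space of distinct triples is proper and cocompact.

By Proposition~\ref{P:rigid}, $G$ permutes the pieces. Let $G_P$ be the stabilizer of $P$. By~\eqref{E:moebius}, restriction to $P$ defines a homomorphism
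\[
\pi\colon G_P\to\Lambda^+.
\]
Let $C$ be its kernel.

\begin{lemma}\label{L:open}
The subgroups $G_P$ and $C$ are open in $G$, the group $C$ is compact, and $\pi(G_P)$ has finite index in $\Lambda^+$.
\end{lemma}

\begin{proof}
Both subgroups are closed and have countable index, so they are open by Baire's theorem. The group $C$ fixes a triple of points, so it is compact.

Let $B$ be a compact set of triples in $\partial X$ that meets every $G$-orbit. If a piece contains a triple from $B$, then the corresponding copy of $A$ passes uniformly close to the centre of that triple. These centres form a bounded set, and $X$ is locally finite. So only finitely many pieces contain a triple from $B$. Let $g_1P,\dots,g_kP$ be those in the $G$-orbit of $P$.

Given a triple $\theta$ in $P$, choose $g\in G$ with $g\theta\in B$. Then $gP=g_iP$ for some $i$, and the element $g_i^{-1}g\in G_P$ moves $\theta$ into $g_i^{-1}B$. So $\pi(G_P)$ acts cocompactly on the triples in $P$. It is therefore a uniform lattice in $\Isom(\bbH^4)$, and it has finite index in $\Lambda^+$.
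\end{proof}

In particular, $G^0<C$ is compact, so $G/G^0$ is quasi-isometric to $X$ as well.

\subsection*{Step 4. The commensurated subgroup is infinitely generated}
We keep the notation of Step~3.

\begin{prop}\label{P:key}
Let $\iota\colon\Gamma\to G$ be a homomorphism from an abstract group such that $\pi(\iota(\Gamma)\cap G_P)$ has finite index in $\Lambda^+$. Then $\iota^{-1}(C)$ is not finitely generated.
\end{prop}

\begin{proof}
By Proposition~\ref{P:rigid}, each $g\in\pi^{-1}(\Lambda)$ induces an automorphism $g_*$ of $W_\sigma$ that covers $\pi(g)$. This defines a homomorphism $\pi^{-1}(\Lambda)\to D_\sigma$ over $\Lambda$. Let $\Theta$ be the image of $\iota(\Gamma)\cap\pi^{-1}(\Lambda)$.

By assumption, $\Theta$ maps onto a finite index subgroup of $\Lambda$. The group $\Theta\cap K$ is a quotient of $\iota^{-1}(C)$, and it is abelian of exponent at most two. If $\iota^{-1}(C)$ were finitely generated, then $\Theta\cap K$ would be finite and $\sigma$ would be periodic.
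\end{proof}

\subsection*{Step 5. Conclusion}
We prove (2). By the remark at the end of Step~3, we may assume that $G=E/E^0$ is compactly generated and quasi-isometric to $X$. Suppose that $\Gamma<E$ is a lattice, and let $\iota\colon\Gamma\to G$ be the projection. Let $E_C<E_P<E$ be the preimages of $C$ and $G_P$. They are open by Lemma~\ref{L:open}. A lattice meets every open subgroup in a lattice~\cite[\S3.2]{BFS}, and we apply this to both groups.

The group $E_P$ maps continuously onto the discrete group $\pi(G_P)$. The image of the lattice $\Gamma\cap E_P$ has finite covolume in $\pi(G_P)$, hence finite index. By Lemma~\ref{L:open} it has finite index in $\Lambda^+$.

The quotient $E_C/E^0=C$ is compact. By the solution of Hilbert's fifth problem~\cite{MZ}, $E_C$ has a compact normal subgroup whose quotient is a Lie group with finitely many components. The lattice $\Gamma\cap E_C$ maps with finite kernel onto a lattice in this Lie group. Lattices in connected Lie groups are finitely generated; see~\cite{GS}. Hence $\iota^{-1}(C)=\Gamma\cap E_C$ is finitely generated. This contradicts Proposition~\ref{P:key}.

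We prove (3). Suppose that the coset graph $\Gamma/\Delta$ is quasi-isometric to $X$. Let $G$ be the closure of the image of $\Gamma$ in the automorphism group of this graph, and let $\iota\colon\Gamma\to G$ be the natural map. Then $G$ is compactly generated and quasi-isometric to $X$.

Since $\iota(\Gamma)$ is dense and $C$ is open, we have $\pi(\iota(\Gamma)\cap G_P)=\pi(G_P)$. The stabilizer in $G$ of the vertex $\Delta$ is compact and open, so it is commensurable with $C$. Its preimage in $\Gamma$ is $\Delta$. Hence $\iota^{-1}(C)$ is commensurable with $\Delta$ and is finitely generated. This again contradicts Proposition~\ref{P:key}, and the proof of Theorem~\ref{T:main} is complete.\qed

\section{Proofs of Theorems~\ref{T:Woess} and~\ref{T:Haglund}}\label{S:applications}

\begin{proof}[Proof of Theorem~\ref{T:Woess}]\hfill{}\\
Let $X_\sigma$ be a member of the family in Theorem~\ref{T:main}, and let $x$ be a vertex of it. Join two points of the orbit $G_\sigma x$ if their distance is at most $R$. For large $R$ this is a connected, locally finite graph that is quasi-isometric to $X_\sigma$.

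The image of $G_\sigma$ in the automorphism group of this graph is closed and vertex-transitive. It is unimodular, being the quotient of $G_\sigma$ by a compact subgroup. A finitely generated discrete group is a lattice in itself, so by Theorem~\ref{T:main}(2) the graph is not quasi-isometric to a Cayley graph.
\end{proof}

For Theorem~\ref{T:Haglund} we need a different instance of Setup~\ref{setup}. We obtain it from the Rips construction, a standard source of non-separable subgroups in hyperbolic groups.

Let $Q_0$ be Thompson's group $T$. It is a finitely presented infinite simple group, and it contains an element $z$ of order two. Put $Q=Q_0\times\bbZ^2$. By Rips~\cite{Rips} there is an exact sequence
\[
1\longrightarrow N\longrightarrow\Lambda\overset{p}{\longrightarrow}Q\longrightarrow1,
\]
where $N$ is finitely generated and $\Lambda$ is a torsion-free, finitely presented $C'(1/6)$ group. The group $\Lambda$ is hyperbolic, and by Wise~\cite{Wise-cub} it acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex $A$.

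The next lemma is well known; compare~\cite{KK}.

\begin{lemma}\label{L:Rips}
The boundary of $\Lambda$ is inseparable.
\end{lemma}

\begin{proof}
The group $N$ is non-trivial because $Q$ has torsion. It is not infinite cyclic because $\Lambda$ is a non-elementary hyperbolic group.

Suppose that $\Lambda$ acts minimally and without a fixed point on a tree with trivial or cyclic edge stabilizers. If $N$ fixes a point, then it acts trivially by minimality, so it is cyclic. This is impossible. Otherwise the minimal $N$-invariant subtree is the whole tree, and $N$ acts cocompactly on it because $N$ is finitely generated. Then an edge stabilizer maps onto a finite index subgroup of $Q$, which is impossible as well.

So $\Lambda$ is one-ended, is not a surface group, and does not split over a cyclic subgroup. By theorems of Swarup~\cite{Swarup} and Bowditch~\cite{Bowditch}, the boundary of such a group is connected and locally connected and has no local cut points. It therefore remains connected after the removal of any finite set.
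\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Haglund}]\hfill{}\\
Choose $a\in\Lambda$ with $p(a)=(1,(1,0))$. This element is not a proper power, so $\gen{a}$ is maximal cyclic. Put
\[
H=p^{-1}\bigl(\gen{z}\times\bbZ\times\{0\}\bigr).
\]
Then $H$ is finitely generated, and by Lemma~\ref{L:Rips} we are in Setup~\ref{setup}.

Let $\chi\colon H\to\{\pm1\}$ be the projection to $\gen{z}$, and let $\psi\colon\Lambda\to\bbZ$ be the last coordinate of $p$. We have $\chi(a)=1$ and $\psi(H)=0$. Every finite index subgroup of $Q$ contains $Q_0$. Hence
\begin{equation}\label{E:nonsep}
\chi(H\cap\Lambda')=\{\pm1\}\quad\text{for every finite index subgroup }\Lambda'<\Lambda.
\end{equation}

For $n\geq1$ put $\Lambda_n=\psi^{-1}(n\bbZ)$, and define a $\Lambda_n$-invariant signing by
\[
\sigma_n(\lambda e_i)=
\begin{cases}
\chi(h_i)&\text{if }\lambda\in\Lambda_n,\\
1&\text{otherwise.}
\end{cases}
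\]
On $W^0$ we have $\sigma_n(\{h\gen{a},h'\gen{a}\})=\chi(h)\chi(h')$. So $\sigma_n$ is switching equivalent to the constant signing $1$ on $W^0$, and likewise on every other component of $W$. It follows that each $\sigma_n$ is homogeneous, and by Proposition~\ref{P:group} all the complexes $X_{\sigma_n}$ are isomorphic.

The discrete group
\[
\Gamma_n=F_{\sigma_n}\rtimes(F\rtimes\Lambda_n)<G_{\sigma_n}
\]
acts properly and cocompactly on $X_{\sigma_n}$, so it is hyperbolic. By Agol's theorem~\cite{Agol}, it has a finite index subgroup that acts freely with a special quotient $M_n$. The universal covers of the $M_n$ are isomorphic. Their boundary contains the inseparable set $P$ and is disconnected by the removal of a pair, so it is not a sphere.

It remains to show that $\Gamma_n$ and $\Gamma_m$ are not commensurable for $n\neq m$. The preimage in $W_{\sigma_n}$ of each component of $W$ has two components. Given a finite index subgroup $\Lambda'<\Lambda_n$, call a component of $W$ \emph{twisted} if some element of $\Lambda'$ preserves it and interchanges the two components above it.

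The components above $W^0$ have the vertex sets $\{(h\gen{a},\varepsilon\chi(h))\mid h\in H\}$ for $\varepsilon=\pm1$. An element $h\in H$ interchanges them exactly when $\chi(h)=-1$. Applying~\eqref{E:nonsep} to $\lambda^{-1}\Lambda'\lambda$, we see that $\lambda W^0$ is twisted for every $\lambda\in\Lambda_n$. On the remaining components $\sigma_n$ is constant equal to $1$. Since $\Lambda'$ does not change the second coordinate of $Y\times\{\pm1\}$, these components are not twisted.

The group $\Lambda$ acts freely on the edges of $W$, so $\Lambda'$ has $r[\Lambda:\Lambda']$ orbits of edges. Of these, $r[\Lambda_n:\Lambda']$ lie in twisted components. The proportion of such orbits is therefore $1/n$, whatever $\Lambda'$ is.

Now let $\varphi$ be an isomorphism between finite index subgroups of $\Gamma_n$ and $\Gamma_m$. It induces a $\varphi$-equivariant homeomorphism $f\colon\partial X_{\sigma_n}\to\partial X_{\sigma_m}$. By Proposition~\ref{P:rigid}, $f(P)$ is a piece. After conjugating by an element of $\Gamma_m$ we may assume that $f(P)=P$.

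The stabilizers of $P$ in $\Gamma_n$ and $\Gamma_m$ are $\Lambda_n$ and $\Lambda_m$. So $\varphi$ restricts to an isomorphism between finite index subgroups $\Lambda'<\Lambda_n$ and $\Lambda''<\Lambda_m$. The isomorphism $f_*\colon W_{\sigma_n}\to W_{\sigma_m}$ is equivariant for this restriction and covers an automorphism of $W$. It therefore matches the $\Lambda'$-orbits of edges of $W$ with the $\Lambda''$-orbits, and twisted components with twisted components. Comparing proportions gives $1/n=1/m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol-RFRS} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BCGM} U. Bader, P.-E. Caprace, T. Gelander and S. Mozes, \emph{Simple groups without lattices}, Bull. Lond. Math. Soc. \textbf{44} (2012), 55--67.

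\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Lattice envelopes}, Duke Math. J. \textbf{169} (2020), 213--278.

\bibitem{BK} H. Bass and R. Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. \textbf{3} (1990), 843--902.

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{Bowditch} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. \textbf{180} (1998), 145--186.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947.

\bibitem{CKM} P.-E. Caprace, M. Kalantar and N. Monod, \emph{A type I conjecture and boundary representations of hyperbolic groups}, Proc. Lond. Math. Soc. \textbf{127} (2023), 447--486.

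\bibitem{CM} C. H. Cashen and N. Macura, \emph{Line patterns in free groups}, Geom. Topol. \textbf{15} (2011), 1419--1475.

\bibitem{Chepoi} V. Chepoi, F. Dragan, B. Estellon, M. Habib and Y. Vax\`es, \emph{Diameters, centers, and approximating trees of $\delta$-hyperbolic geodesic spaces and graphs}, Proc. 24th Symposium on Computational Geometry, ACM, 2008, 59--68.

\bibitem{Cornulier} Y. Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, in: New directions in locally compact groups, Cambridge Univ. Press, 2018; arXiv:1212.2229.

\bibitem{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries I: spaces not quasi-isometric to Cayley graphs}, Ann. of Math. \textbf{176} (2012), 221--260.

\bibitem{GS} T. Gelander and R. Slutsky, \emph{On the minimal size of a generating set of lattices in Lie groups}, J. Lie Theory \textbf{30} (2020), 33--40.

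\bibitem{Hagen} M. F. Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. \textbf{7} (2014), 385--418.

\bibitem{Haglund06} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. \textbf{6} (2006), 949--1024.

\bibitem{Haglund08} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata \textbf{135} (2008), 167--209.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{Huang} J. Huang, \emph{Commensurability of groups quasi-isometric to RAAGs}, Invent. Math. \textbf{213} (2018), 1179--1247.

\bibitem{JNW} K. Jankiewicz, S. Norin and D. T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021), 957--987.

\bibitem{KK} M. Kapovich and B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000), 647--669.

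\bibitem{Kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem{Leighton} F. T. Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B \textbf{33} (1982), 231--238.

\bibitem{Margolis} A. Margolis, \emph{Discretisable quasi-actions I: topological completions and hyperbolicity}, arXiv:2207.04401.

\bibitem{MSSW} A. Margolis, S. Shepherd, E. Stark and D. Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. Lond. Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{SW} M. Sageev and D. T. Wise, \emph{Cores for quasiconvex actions}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2731--2741.

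\bibitem{dlST} M. de la Salle and R. Tessera, \emph{Characterizing a vertex-transitive graph by a large ball}, J. Topol. \textbf{12} (2019), 705--743.

\bibitem{Schwartz} R. E. Schwartz, \emph{Symmetric patterns of geodesics and automorphisms of surface groups}, Invent. Math. \textbf{128} (1997), 177--199.

\bibitem{Shepherd} S. Shepherd, \emph{Commensurability of lattices in right-angled buildings}, Adv. Math. \textbf{441} (2024), 109522.

\bibitem{ShW} S. Shepherd and D. J. Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, J. Reine Angew. Math. \textbf{782} (2022), 121--173.

\bibitem{Swarup} G. A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996), 98--100.

\bibitem{Wise-cub} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004), 150--214.

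\bibitem{Wise-CSC} D. T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82} (2007), 683--724.

\bibitem{Woess} W. Woess, \emph{Topological groups and infinite graphs}, Discrete Math. \textbf{95} (1991), 373--384.

\bibitem{Woodhouse} D. J. Woodhouse, \emph{Leighton's theorem and regular cube complexes}, Algebr. Geom. Topol. \textbf{23} (2023), 3395--3415.

\end{thebibliography}

\end{document}
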